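\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\HH}{\mathbb H}\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}\newcommand{\EE}{\mathbb E}\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}\newcommand{\cO}{\mathcal O}\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\by}{\mathbf y}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\odd}{odd}\DeclareMathOperator{\side}{side}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title{All correlation functions of layering and edge fields\\ in the Brownian loop soup}
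\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Brownian loop soup carries two families of scalar primary fields. Layering operators record which loops surround a point, and edge operators count the loop boundaries passing near it. Their correlation functions were known to exist, but their four-point functions in the plane were available only through predictions of Gamsa--Cardy and Simmons--Cardy. We rigorously compute all $n$-point functions of these fields, including the higher-order and charged edge operators, in the plane and in every simply connected domain. The answer is given by explicit Coulomb gas integrals. The main step is a proof that the mass of self-avoiding loops surrounding an odd number of marked points satisfies null-vector equations at interior points. In the plane this mass equals, up to an additive constant, one fifth of the entropy of an explicit gas. The two predictions follow as corollaries.
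\end{abstract}

\section{Introduction}

The Brownian loop soup (BLS) \cite{LW} is a conformally invariant Poisson process of planar loops with intensity $\lambda>0$. The outer boundaries of its loops are governed by Werner's measure on self-avoiding loops \cite{Wer}, which is also the SLE$_{8/3}$ loop measure \cite{Zhan}. From these boundaries Camia, Gandolfi and Kleban \cite{CGK} built the layering operators $\cO_\beta$, of dimension $\Delta(\beta)=\frac{\lambda}{10}(1-\cos\beta)$. Camia, Foit, Gandolfi and Kleban \cite{CFGK2} added the edge operator $\cE$, of dimensions $(1/3,1/3)$, with its higher-order and charged versions $\cE^{(k)}_\beta$. Their main theorem says that the $n$-point functions of $\cE$ and $\cE^{(k)}$ exist and are conformally covariant. It does not identify them.

Few values are known rigorously. The layering functions of at most three points in the plane, and of two points in the half-plane, were obtained in \cite{CFGK1} with the help of \cite{BV,HWZ}. The four-point functions and edge structure constants in \cite{CFGK1,CFGK2} rest on the field-theoretic computations of Gamsa and Cardy \cite{GC} and Simmons and Cardy \cite{SC}. More recently, three-point functions of loop models have been computed \cite{ACSW,ACJ}, and disk two-point functions have been derived from a formal spectral resolution \cite{JSW}. Cai \cite{Cai} determined boundary four-point connectivities, and asked for a probabilistic interpretation of the bulk equations of \cite{GC}.

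In this paper we prove those equations for the self-avoiding loop, with any number of points, and we solve them. This determines every correlation function of the fields $\cE^{(k)}_\beta$.

Several ideas are borrowed. That a twist field should be degenerate at level two is the proposal of \cite{GC}. Deriving Ward identities from conformal restriction follows \cite{DRC,BJ}. Screening integrals go back to Dotsenko and Fateev \cite{DF}; see \cite{Sch} for the half-plane, \cite{Dub} for SLE, and \cite{FK} for a uniqueness theorem on the real line. Extracting a Green's function from two merging points appears in \cite{SC,BV}, and Alekseev \cite{Ale} used it non-rigorously for many points of a chordal curve. The new ingredient is a local argument that transfers the null vector from Schramm's one-point formula to arbitrary correlations. It works because the four-arm exponent $35/12$ exceeds $2$.

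\subsection{Preliminary definitions}

Let $\mu$ be the image of the Brownian loop measure under the outer boundary map, and $\mu_D$ its restriction to loops in $D$. A conformal map between simply connected domains $D,D'$ of the sphere sends $\mu_D$ to $\mu_{D'}$ \cite{Wer}; we call this \emph{conformal restriction}. Writing $\bar\ell$ for the interior of $\ell$, we also have \cite{CGK}
\begin{equation}\label{log}
\mu(z\in\bar\ell,\ \delta<\diam\ell\le R)=\tfrac15\log(R/\delta).
\end{equation}
Let $\sigma(y)=-1$ if $y\in\bar\ell$ and $\sigma(y)=1$ otherwise. For a finite set $Y$ put $\sigma_Y=\prod_{y\in Y}\sigma(y)$ and $\odd_Y=(1-\sigma_Y)/2$. Then $s(z,z'):=\odd_{\{z,z'\}}$ indicates that $\ell$ separates $z$ from $z'$. We write $z_{ij}=z_i-z_j$.

Let $D$ be the plane or a proper simply connected domain. The \emph{twist weight} of $Y\subset D$, with $|Y|$ even if $D=\C$, is
\begin{equation}
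W_D(Y)=\mu_D(\odd_Y;\ \diam\ell>\delta)-|Y|\Lambda_\delta,\qquad \Lambda_\delta=\tfrac15\log(1/\delta)+\Lambda .
\end{equation}
It is finite and continuous by Lemma \ref{arms}, and independent of small $\delta$ by \eqref{log}. The constant $\Lambda$ can be chosen so that \cite{HWZ,CFGK1}
\begin{equation}\label{base}
W_\C(y_1,y_2)=\tfrac25\log|y_{12}|,\qquad W_\HH(y)=\tfrac15\log(2\im y)-\tfrac{\pi}{5\sqrt3}.
\end{equation}
For a conformal map $f:D\to D'$, conformal restriction and \eqref{log} give
\begin{equation}\label{cov}
W_D(Y)=W_{D'}(f(Y))-\tfrac15\textstyle\sum_{y\in Y}\log|f'(y)|.
\end{equation}

Let $\one_\eps(z)$ indicate that $\ell$ meets the disk $B_\eps(z)$. For $Z=\{z_1,\dots,z_k\}$ disjoint from $Y$, with $k\ge1$, the \emph{edge weight} is
\begin{equation}\label{edge}
\hat\alpha_D(Z;Y)=\lim_{\eps\to0}(\hat c\,\eps^{-2/3})^k\,\mu_D\Big((\sigma_Y-\one_{k=1})\prod_j\one_\eps(z_j)\Big).
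\end{equation}
The constant $\hat c>0$ is fixed by $\hat\alpha_\C(z_1,z_2;\emptyset)=|z_{12}|^{-4/3}$. For $Y=\emptyset$ and $k\geq 2$ this is the weight $\hat\alpha_D^{z_1,\dots,z_k}$ of \cite{CFGK2}. There a percolation three-arm probability replaces $\eps^{2/3}$, which makes no difference after normalization.

Finally, keep the loops of the soup with diameter above $\delta$ and give them independent fair signs. Let $N(z)$ be the sum of the signs of the loops around $z$, and $N_\eps(z)$ the number of loops meeting $B_\eps(z)$. With $\tilde\xi=\xi\hat c\,\eps^{-2/3}\lambda^{-1/2}$, the fields of \cite{CFGK2} are the coefficients of the formal series
\begin{equation}\label{fields}
\sum_{k\ge0}\frac{\xi^k}{\sqrt{k!}}\cE^{(k)}_\beta(z)=\lim_{\eps\to0}\lim_{\delta\to0}
e^{\lambda(1-\cos\beta)\Lambda_\delta+i\beta N(z)}\,(1+\tilde\xi)^{N_\eps(z)}\,e^{-\tilde\xi\lambda\mu_D(\one_\eps(z)\chi_z;\,\diam\ell>\delta)},
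\end{equation}
up to the choice of factorial. Here $\chi_z=\cos(\beta\one_{z\in\bar\ell})$, and the limits are taken inside correlation functions. In particular $\cO_\beta=\cE_\beta^{(0)}$ and $\cE=\cE_0^{(1)}$.

\subsection{Summary of the main results}

Set
\[
g=\frac{\Gamma(1/3)}{\Gamma(2/3)},\qquad \mathsf a=\pi g^3,\qquad \mathsf b=\frac{2\pi\Gamma(1/3)}{\Gamma(2/3)^2},\qquad K=\sqrt{\frac{9}{5g^3}} .
\]
Let $D\in\{\C,\HH\}$, and let $\by$ be a configuration of points of $D$ with charges $1$ or $2$ and total charge $E$, even if $D=\C$. Add mobile particles of charge $-2$, with $p$ of them in $D$, $q$ of them on $\partial D$, and $2p+q=E$. In the plane $q=0$, and
\[
H=\sum ee'\log|y-y'|,
\]
summed over unordered pairs of particles with charges $e,e'$ and positions $y,y'$. In the half-plane, first give each particle of $\HH$ a mirror image with the same charge, and let $H$ be half of this sum. Define
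\begin{equation}\label{gas}
\cW_D(\by)=-\frac{2}{15}\sum_{p,q}\frac{1}{p!\,q!\,\mathsf a^p\,\mathsf b^q}\int_{D^p\times\R^q}\Big(H+\frac{7\pi}{2\sqrt3}\,q\Big)e^{2H/3}.
\end{equation}
The integrals converge absolutely when all charges in $\by$ are $1$. At points of charge $2$ we take Hadamard's finite part, specified in Section \ref{sec:gas}.

\begin{itemize}
\item The twist weights are (Theorem \ref{thm:twist})
\begin{equation}\label{main1}
W_D(Y)=\cW_D(Y),
\end{equation}
where the points of $Y$ have charge $1$.

\item The limits \eqref{edge} exist, with a polynomial rate. Writing $2Z$ for the points of $Z$ with charge $2$, they equal (Theorem \ref{thm:edge})
\begin{equation}\label{main2}
\hat\alpha_D(Z;Y)=-2(-2K)^{-k}\big[\cW_D(2Z,Y)-\one_{k=1}\cW_D(2Z)\big].
\end{equation}

\item For distinct $z_1,\dots,z_n$ and real $\beta_1,\dots,\beta_n$, with $\sum\beta_j\in2\pi\mathbb Z$ if $D=\C$, we have (Theorem \ref{thm:all})
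\begin{equation}\label{main3}
\Big\langle\prod_{j=1}^n\sum_{k\ge0}\frac{\xi_j^k}{\sqrt{k!}}\cE^{(k)}_{\beta_j}(z_j)\Big\rangle_D
=\exp\Big[-2\lambda\sum_Sc_SW_D(z_S)+\sum_{\substack{J\ne\emptyset\\ S\cap J=\emptyset}}\lambda^{1-|J|/2}\,c_S\,\hat\alpha_D(z_J;z_S)\prod_{j\in J}\xi_j\Big].
\end{equation}
Here $S,J\subset\{1,\dots,n\}$, $z_S=\{z_j:j\in S\}$, and
\[
c_S=\cos\Big(\frac12\sum_j\beta_j-\frac\pi2|S|\Big)\prod_{j\in S}\sin\frac{\beta_j}2\prod_{j\notin S}\cos\frac{\beta_j}2 .
\]
In the plane only even sets $S$ contribute. Other simply connected domains are reached by conformal covariance.

\item The formulas of Gamsa--Cardy and Simmons--Cardy are true (Corollaries \ref{cor:GC} and \ref{cor:SC}). So are the four-point functions and edge structure constants deduced from them in \cite{CFGK1,CFGK2}.
\end{itemize}

\subsection{Structure of the paper}

Section \ref{sec:local} describes a loop near a fixed point, and Section \ref{sec:null} derives the null-vector equations. They are solved in Section \ref{sec:gas}. Section \ref{sec:edge} treats the edge operators, and Section \ref{sec:mixed} the mixed four-point function. The lemmas are proved in the appendix. No prediction from physics is used as an input.

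\section{Loops near a point}\label{sec:local}

Give $\ell$ a uniformly random orientation $o=\pm1$, with $o=1$ for counterclockwise. Then $\side(z):=o\,\sigma(z)$ equals $1$ to the right of $\ell$ and $-1$ to its left. If $\ell$ meets a closed set $P$, its \emph{excursions from $P$} are the closures of the components of $\ell\setminus P$.

\begin{lemma}\label{arms}
Suppose the disks $B_{2R}(z_1),\dots,B_{2R}(z_k)$ are disjoint and $r_j\le R/8$. Let $\cN_j$ count the excursions from $\overline{B_{r_j}(z_j)}$ that leave $B_R(z_j)$. For each $\epsilon>0$, locally uniformly in the points,
\begin{align*}
\mu(\cN_1;\ \cN_j\ge1\ \forall j)&\le C\,r_1^{2/3-\epsilon}\textstyle\prod_{j\ge2}r_j^{2/3-\epsilon},\\
\mu(\cN_1;\ \cN_1\ge2,\ \cN_j\ge1\ \forall j)&\le C\,r_1^{35/12-\epsilon}\textstyle\prod_{j\ge2}r_j^{2/3-\epsilon}.
\end{align*}
\end{lemma}

For an oriented simple arc $\gamma$, let $\EE_\gamma$ denote expectation for the loop obtained by completing $\gamma$ with a chordal SLE$_{8/3}$ in $\hat\C\setminus\gamma$. For a filled ellipse $P$, define a measure on arcs by $\int F\,d\nu_P=\mu(\sum_\gamma F(\gamma))$, where the sum runs over the excursions from $P$.

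\begin{lemma}\label{markov}
For $F\ge0$ we have $\mu(\sum_\gamma F(\gamma,\ell))=\int\EE_\gamma[F(\gamma,\ell)]\,\nu_P(d\gamma)$.
\end{lemma}

Call a bounded function $G$ of the oriented loop \emph{remote from $z$} if, for some $R>0$, it vanishes on loops in $\overline{B_R(z)}$ and depends only on the following data: the part of $\ell$ outside this disk, and the winding numbers around points outside it. These data determine $o$, which is the sum of the winding numbers on the two sides of $\ell$.

Let $P\subset B_{2r}(z)$ be a filled ellipse, and let $\cN$ count the excursions from $\overline{B_{2r}(z)}$ that leave $B_R(z)$. For an excursion $\gamma$ from $P$, let $G(\gamma)$ be the value of $G$ on the loop obtained by closing $\gamma$ with a chord. If $\ell$ meets $P$ and $\cN\le1$, then $G(\ell)=\sum_\gamma G(\gamma)$, because changing a loop inside $B_R(z)$ affects none of the data. By Lemma \ref{markov}, for bounded $X$,
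\begin{equation}\label{local}
\Big|\mu(XG;\ \ell\cap P\ne\emptyset)-\int G(\gamma)\,\EE_\gamma[X]\,\nu_P(d\gamma)\Big|\le\|X\|_\infty\,\mu\Big(|G(\ell)|+\sum_\gamma|G(\gamma)|;\ \cN\ge2\Big).
\end{equation}
By Lemma \ref{arms}, the right side is $O(r^{5/2})$ and $\int|G|\,d\nu_P=O(1)$.

Next we deform the plane at $z$. For $|\tau|<r^2/4$ let
\[
\varphi_\tau(w)=w+\frac{\tau}{w-z}\quad\text{if }|w-z|\ge\frac r2,\qquad
\varphi_\tau(w)=w+\frac{4\tau}{r^2}\,\overline{(w-z)}\quad\text{otherwise.}
\]
This is a quasiconformal homeomorphism of $\hat\C$ that fixes $z$ and $\infty$ and is conformal off $\overline{B_{r/2}(z)}$. Put $P=\overline{B_r(z)}$ and $P_\tau=\varphi_\tau(P)$, a filled ellipse. The following is Schiffer's interior variation.

\begin{lemma}\label{schiffer}
Let $\Omega\supset B_r(z)$, let $f:\Omega\to\HH$ be conformal, and put $\zeta=f(z)$. Normalize the conformal map $f_\tau:\varphi_\tau(\Omega)\to\HH$ so that $\psi_\tau=f_\tau\circ\varphi_\tau\circ f^{-1}$, extended by reflection, is $w+o(1)$ at infinity. Then at $\tau=0$, for $w\notin f(\overline{B_{r/2}(z)})$,
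\[
\partial_\tau\psi_\tau(w)=\frac{f'(z)^2}{w-\zeta},\qquad \partial_\tau f_\tau(z)=-\frac32f''(z),\qquad \partial_\tau\overline{f_\tau(z)}=\frac{f'(z)^2}{\bar\zeta-\zeta}.
\]
\end{lemma}

The next lemma is the null-vector relation for a single excursion.

\begin{lemma}\label{null}
The measure $\nu_{P_\tau}$ is the image under $\varphi_\tau$ of $M_\gamma(\tau)\,\nu_P(d\gamma)$ for a density $M_\gamma(\tau)$ with the following properties. The functions
\[
A_\gamma(\tau)=M_\gamma(\tau)\,\EE_{\varphi_\tau(\gamma)}[\side(z)],\qquad \tilde A_\gamma(\eta)=\EE_\gamma[\side(z+\eta)]
\]
extend holomorphically in $(\tau,\bar\tau)$ and $(\eta,\bar\eta)$ to bidisks of radii $cr^2$ and $cr$. There they are bounded by $C$, with $c$ and $C$ universal. Moreover,
\begin{equation}\label{nullone}
\partial_\tau A_\gamma(0)+\tfrac32\,\partial_\eta^2\tilde A_\gamma(0)=0 .
\end{equation}
\end{lemma}

\section{Null-vector equations}\label{sec:null}

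Let $D\in\{\C,\HH\}$ and $(\zeta_1,\dots,\zeta_{2n})=(y_1,\dots,y_n,\bar y_1,\dots,\bar y_n)$, with Wirtinger derivatives $\partial_i$. Two distinct indices are \emph{coupled}, written $i\sim l$, if $D=\HH$, or if $D=\C$ and they lie in the same half of the list. Define
\[
\cD_i^t=\frac1t\,\partial_i^2+\sum_{l\sim i}\Big(\frac{\partial_l}{\zeta_l-\zeta_i}-\frac{h}{(\zeta_l-\zeta_i)^2}\Big),\qquad h=\frac{3t}4-\frac12,\qquad \cD_i=\cD_i^{2/3}.
\]

\begin{proposition}\label{bpz}
In the sense of distributions, for every $i$,
\begin{equation}\label{pde}
\cD_iW_D(y_1,\dots,y_n)=-\frac1{10}\sum_{l\sim i}\frac1{(\zeta_l-\zeta_i)^2}.
\end{equation}
\end{proposition}

\begin{proof}
By symmetry and conjugation we may take $i=1$; write $z=y_1$. The functions \eqref{base} satisfy \eqref{pde} by direct computation, and we subtract them.
\begin{itemize}
\item In the plane let $U=W(z,y_2,\dots,y_n)-W(z,y_2)$, $Y'=\{y_3,\dots,y_n\}$ and $G=o\,\sigma(y_2)\odd_{Y'}$.
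\item In the half-plane let $U=W(z,y_2,\dots,y_n)-W(z)$, $Y'=\{y_2,\dots,y_n\}$ and $G=o\,\one_{\ell\subset\HH}\odd_{Y'}$.
\end{itemize}
In both cases $G$ is remote from $z$, and
\[
U=\mu(\side(z)\,G;\ \diam\ell>\delta)-|Y'|\Lambda_\delta .
\]
Consider the two functions, neither of which depends on $r$,
\[
\Xi(\tau)=U_{\varphi_\tau(D)}\big(z,\varphi_\tau(y_2),\dots,\varphi_\tau(y_n)\big)-\frac15\sum_{y\in Y'}\log|\varphi_\tau'(y)|,\qquad
\tilde\Xi(\eta)=U_D(z+\eta,y_2,\dots,y_n).
\]

The loops avoiding $P$ contribute to $\tilde\Xi(\eta)$ an amount $\Xi_0$ that does not depend on $|\eta|<r$. The loops avoiding $P_\tau$ contribute the same amount to $\Xi(\tau)$, by conformal restriction. Indeed, by \eqref{log}, the logarithms in $\Xi$ compensate for the change of cutoff at the points of $Y'$. For the remaining loops we use \eqref{local} and Lemma \ref{null}:
\[
\Xi(\tau)=\Xi_0+\int GA_\gamma(\tau)\,d\nu_P+O(r^{5/2}),\qquad
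\tilde\Xi(\eta)=\Xi_0+\int G\tilde A_\gamma(\eta)\,d\nu_P+O(r^{5/2}).
\]

Choose $\phi_1,\phi_2\in C_c^\infty(\DD)$ with $\int\phi_mQ=\partial^mQ(0)$ for all polynomials $Q(w,\bar w)$ of degree at most $12$. Put $r=\rho^{5/6}$. Taylor's formula, the bounds of Lemma \ref{null} and \eqref{nullone} give
\begin{equation}\label{diff}
\rho^{-2}\!\int\!\phi_1(w)\,\Xi(\rho^2w)\,d^2w+\tfrac32\rho^{-2}\!\int\!\phi_2(w)\,\tilde\Xi(\rho w)\,d^2w=O\big(\rho^{-2}(r^{5/2}+(\rho/r)^{13})\big)=O(\rho^{1/12}),
\end{equation}
locally uniformly in the points.

For $D=\C$ we have $\varphi_\tau(D)=D$. For $D=\HH$, apply \eqref{cov} and Lemma \ref{schiffer} with $f$ the identity:
\[
\Xi(\tau)=U_\HH\big(f_\tau(z),\psi_\tau(y_2),\dots,\psi_\tau(y_n)\big)-\frac15\sum_{y\in Y'}\log|\psi_\tau'(y)|.
\]
In either case $\Xi$ is $U$ composed with a smooth family of local diffeomorphisms, plus a smooth function. The $\tau$-derivative of this family at $0$ is the vector field $\sum_{l\sim1}(\zeta_l-z)^{-1}\partial_l$. Hence, as $\rho\to0$, the left side of \eqref{diff} converges in distributions to $\cD_1U+\frac1{10}\sum(\zeta_l-z)^{-2}$. The sum runs over $Y'$, together with its mirror image if $D=\HH$. This limit is zero, which proves \eqref{pde}.
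\end{proof}

These equations, together with boundary values, determine the solution.

\begin{lemma}\label{unique}
Let $U$ be a continuous function of $n\geq1$ distinct points of $D$, with $n\ge2$ if $D=\C$. Suppose that $U$ is invariant under dilations and that $\cD_iU=0$ for all $i$. Suppose also that $U\to0$ when one point tends to another and, if $D=\HH$, when one point descends vertically to $\R$. Then $U=0$.
\end{lemma}

\section{The Coulomb gas}\label{sec:gas}

Take $t\in\C$ with $|t-\frac23|<\frac1{48}$, and set
\[
\mathsf a(t)=\int_\C\frac{d^2w}{|w(w-1)|^{2t}}=\frac{\pi\,\Gamma(1-t)^2\,\Gamma(2t-1)}{\Gamma(t)^2\,\Gamma(2-2t)},\qquad
\mathsf b_0(t)=\int_\R\frac{du}{(u^2+\frac14)^t}=\frac{2\pi\,\Gamma(2t-1)}{\Gamma(t)^2}.
\]
Let $\mathsf b(t)=\mathsf b_0(t)\,e^{-\frac{\sqrt3\pi}2(t-2/3)}$ and
\[
F(\by;t)=\sum_{p,q}\frac1{p!\,q!\,\mathsf a(t)^p\,\mathsf b(t)^q}\int_{D^p\times\R^q}e^{tH}.
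\]
Near a point $z$ of charge $2$ the factor $|w-z|^{-4t}$ is not integrable. After a partition of unity in each variable, we interpret it as the functional
\begin{equation}\label{fp}
\phi\mapsto\int_\C|w-z|^{-4t}\big(\phi(w)-\phi(z)\big)\,d^2w,\qquad \phi\in C^1_c .
\end{equation}
At $t=2/3$ we have $\mathsf a(t)=\mathsf a$, $\mathsf b(t)=\mathsf b$, $\mathsf a'=0$ and $\mathsf b'/\mathsf b=-7\pi/(2\sqrt3)$. Thus \eqref{gas} means
\begin{equation}\label{dt}
\cW_D(\by)=-\tfrac2{15}\,\partial_tF(\by;t)\big|_{t=2/3}.
\end{equation}
The simplest cases are $F=|y_{12}|^{2-3t}$ for two unit charges in $\C$, and $F=(\mathsf b_0/\mathsf b)(2\im y)^{1-3t/2}$ for one unit charge in $\HH$. Their derivatives reproduce \eqref{base}.

\begin{lemma}\label{coulomb}
The function $F$ is continuous in the points and holomorphic in $t$. The following statements hold uniformly in $t$.
\begin{enumerate}
\item[(i)] For $n$ unit charges, $\cD_i^tF=0$ and $F$ is homogeneous of degree $-2hn$.
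\item[(ii)] For unit charges at $z$ and $z+v$, and any $\by$, as $v\to0$,
\[
F(z,z+v,\by)=|v|^{2-3t}\big(F(\by)+O(|v|)\big)+|v|^t\big(F(2z,\by)+O(|v|^{1/4})\big),
\]
where both brackets are holomorphic in $t$.
\item[(iii)] For unit charges in $\HH$, $F(z,\by)/F(z)\to F(\by)$ as $z$ descends vertically to $\R$.
\end{enumerate}
\end{lemma}

\begin{theorem}\label{thm:twist}
For $D\in\{\C,\HH\}$ and any set $Y$ of unit charges, of even size if $D=\C$, we have $F(Y;\frac23)=1$ and $W_D(Y)=\cW_D(Y)$.
\end{theorem}

\begin{proof}
We use induction on $n=|Y|$, starting from the empty set and \eqref{base}. By Lemma \ref{coulomb} and the induction hypothesis, $F(\cdot\,;\frac23)-1$ satisfies the assumptions of Lemma \ref{unique}. So it vanishes.

Differentiating Lemma \ref{coulomb}(i) in $t$ now shows that $\cW$ solves \eqref{pde}. It also shows that dilation by $\rho$ increases $\cW$ by $\frac n5\log\rho$. The same two facts hold for $W$. By Cauchy's formula in $t$, parts (ii) and (iii) give
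\[
\cW(z,z+v,Y')-\tfrac25\log|v|\to\cW(Y')\quad(v\to0),\qquad \cW(z,Y')-\cW(z)\to\cW(Y')\quad(\im z\to0).
\]

The weight $W$ has the same limits. For disjoint sets,
\[
W_D(Y''\cup Y')=W_D(Y'')+W_D(Y')-2\mu_D(\odd_{Y''}\odd_{Y'}).
\]
Take $Y''=\{z,z+v\}$ or $Y''=\{z\}$. The last term involves only loops of diameter bounded below that meet a shrinking disk, so it tends to $0$ by Lemma \ref{arms}. For the same reason $W_\C(z,z+v)-W_\HH(z,z+v)\to0$. Lemma \ref{unique} therefore applies to $W-\cW$.
\end{proof}

In the plane, with $|Y|=2N$, the theorem says that $\mathsf p=e^{2H/3}/(N!\,\mathsf a^N)$ is a probability density on $\C^N$, and that
\[
W_\C(Y)=\tfrac15\Big(-\int \mathsf p\log\mathsf p-\log(N!\,\mathsf a^N)\Big).
\]
For four points the answer can be written with a single integral.

\begin{corollary}[Gamsa--Cardy formula]\label{cor:GC}
Let $x=z_{12}z_{34}/(z_{13}z_{24})$. The mass of the loops that separate $\{z_1,z_3\}$ from $\{z_2,z_4\}$ is
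\[
\cP(x)=\frac1{5\pi g^3}\int_\C\frac{\log|1-x/w|}{|w(1-w)|^{4/3}}\,d^2w .
\]
For $|x|<1$ this equals
\[
-\tfrac1{10}\re\big[x\,{}_3F_2(1,1,\tfrac43;2,\tfrac53;x)\big]+\tfrac{9}{10g^3}\,|x(1-x)|^{2/3}\,\big|{}_2F_1(\tfrac23,1;\tfrac43;x)\big|^2 .
\]
In particular, as $x\to0$,
\begin{equation}\label{K}
\mu\big(s(z_1,z_2)\,s(z_3,z_4)\big)=K^2|x|^{2/3}+O(|x|).
\end{equation}
\end{corollary}

\begin{proof}
By M\"obius invariance the mass is a function $\cP(x)$. Expanding the indicator of the event in products of $\sigma$'s gives
\[
W_\C(z_1,\dots,z_4)=\tfrac25\log\Big|\frac{z_{12}z_{34}z_{14}z_{23}}{z_{13}z_{24}}\Big|-4\cP(x).
\]
The collision limits of $W$ show that $\cP\to0$ at $0$ and at $1$, and that $\cP=\frac15\log|x|+O(1)$ at infinity. Equation \eqref{pde} for $z_2$, evaluated at $(0,x,1,\infty)$, reads
\[
\tfrac32x(1-x)\,\partial_x^2\cP+(1-2x)\,\partial_x\cP=-\tfrac1{20}.
\]
The ${}_3F_2$ term solves this equation and its conjugate. The homogeneous equation has the solutions $1$ and
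\[
I(x)=\int_0^x(u(1-u))^{-2/3}du=3\,(x(1-x))^{1/3}\,{}_2F_1(\tfrac23,1;\tfrac43;x).
\]
Since $\cP$ is single-valued and vanishes at $0$, it is the ${}_3F_2$ term plus $c|I|^2$ for some constant $c$. Hence $\partial\bar\partial\cP=c\,|x(1-x)|^{-4/3}$, everywhere off $\{0,1\}$ by analytic continuation.

The difference $\cP-\frac{2c}\pi\int\log|1-x/w|\,|w(1-w)|^{-4/3}d^2w$ is therefore harmonic, has removable singularities, grows at most logarithmically, and vanishes at $0$. So it is zero. The behavior at infinity gives $2c\,\mathsf a/\pi=1/5$, that is, $c=1/(10g^3)$. Finally, the left side of \eqref{K} is $\cP(x)+\cP(x/(x-1))$.
\end{proof}

\section{The edge operators}\label{sec:edge}

To reach the edge weights we show that meeting a small disk and separating two nearby points are equivalent ways of detecting a loop. A \emph{probe} of size $\eps_j$ at $z_j$ is one of the variables
\[
X_j=c_1\eps_j^{-2/3}\one_{\eps_j}(z_j)\qquad\text{or}\qquad X_j=c_2\eps_j^{-2/3}s(z_j,z_j+v_j),\quad |v_j|=\eps_j .
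\]

\begin{lemma}\label{probes}
There are universal constants $c_1,c_2>0$ such that the following hold for every domain $D$ and all disjoint finite sets $Z,Y\subset D$ with $|Z|=k\geq1$.
\begin{enumerate}
\item[(i)] As $\max_j\eps_j\to0$, the quantity $\mu_D\big((\sigma_Y-\one_{k=1})\prod_jX_j\big)$ converges, locally uniformly, with an error bounded by a power of $\max_j\eps_j$. The limit does not depend on the types of the probes or on the directions $v_j$.
\item[(ii)] Suppose all probes are of the first type and have equal size. If factors $\sigma(z_j)$ are inserted for a nonempty set of indices $j$, the limit is $0$.
\end{enumerate}
\end{lemma}

\begin{theorem}\label{thm:edge}
The limits \eqref{edge} exist with a polynomial rate. For a conformal map $f:D\to D'$,
\[
\hat\alpha_D(Z;Y)=\prod_j|f'(z_j)|^{2/3}\,\hat\alpha_{D'}(f(Z);f(Y)).
\]
For $D\in\{\C,\HH\}$, with $|Y|$ even if $D=\C$, they are given by \eqref{main2}.
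\end{theorem}

\begin{proof}
Existence is Lemma \ref{probes}(i). For covariance, squeeze $f(B_\eps(z_j))$ between disks of radii $|f'(z_j)|\eps(1\pm C\eps)$ and use the lemma with unequal sizes, writing $\sigma_Y=1-2\odd_Y$. The same argument gives M\"obius covariance in the plane when $|Y|$ is even. By \eqref{K}, the normalization is $\hat c=c_1/(c_2K)$, so
\begin{equation}\label{split}
\hat\alpha_D(Z;Y)=K^{-k}\lim\ \prod_j|v_j|^{-2/3}\,\mu_D\Big((\sigma_Y-\one_{k=1})\prod_js(z_j,z_j+v_j)\Big).
\end{equation}

We claim that $F(\by;\frac23)=0$ whenever $\by$ contains a charge $2$. By induction on the number of such charges and Theorem \ref{thm:twist}, we have $F(z,z+v,\by;\frac23)=F(\by;\frac23)$. Lemma \ref{coulomb}(ii) then forces $F(2z,\by;\frac23)=0$, proving the claim. Differentiating Lemma \ref{coulomb}(ii) in $t$ now gives
\begin{equation}\label{ope}
\cW(z,z+v,\by)=\cW(\by)+\tfrac25F(\by;\tfrac23)\log|v|+|v|^{2/3}\cW(2z,\by)+o(|v|^{2/3}).
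\end{equation}

Let $k\ge2$ and $Y_J=Y\cup\bigcup_{j\in J}\{z_j,z_j+v_j\}$. Expanding the product in \eqref{split} and using Theorem \ref{thm:twist},
\begin{equation}\label{incl}
\mu_D\Big(\sigma_Y\prod_js(z_j,z_j+v_j)\Big)=-2^{1-k}\sum_{J\subset\{1,\dots,k\}}(-1)^{|J|}\,\cW(Y_J).
\end{equation}
The cutoff terms cancel because $\sum_J(-1)^{|J|}|Y_J|=0$. Since the joint limit \eqref{split} exists, we may send $v_1,\dots,v_k$ to $0$ in turn, using \eqref{ope} each time. At the first step the logarithms cancel in the alternating sum. At later steps they are absent, by the claim. The result is $-2^{1-k}(-1)^k\cW(2Z,Y)$, which gives \eqref{main2}.

For $k=1$, the mass in \eqref{split} is $\cW(z_1,z_1+v_1,Y)-\cW(z_1,z_1+v_1)-\cW(Y)$, and \eqref{ope} applies directly.
\end{proof}

\begin{theorem}\label{thm:all}
In the plane and in every simply connected domain, all correlation functions of the fields \eqref{fields} at distinct points exist and are given by \eqref{main3}. In the plane we assume $\sum\beta_j\in2\pi\mathbb Z$.
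\end{theorem}

\begin{proof}
Averaging over the sign of a loop produces the factor $\chi=\cos(\sum_j\beta_j\one_{z_j\in\bar\ell})$. Since $e^{i\beta\one_{z\in\bar\ell}}=e^{i\beta/2}(\cos\frac\beta2-i\sigma(z)\sin\frac\beta2)$, we have $\chi=\sum_Sc_S\sigma_{z_S}$. In particular $\sum_Sc_S=1$ and $2\sum_{S\ni j}c_S=1-\cos\beta_j$. By the exponential formula for Poisson processes, the logarithm of the cutoff correlation is
\[
\lambda\sum_j(1-\cos\beta_j)\Lambda_\delta+\lambda\,\mu_D\Big(\chi\prod_j\big(1+\tilde\xi_j\one_\eps(z_j)\big)-1-\sum_j\tilde\xi_j\one_\eps(z_j)\chi_{z_j};\ \diam\ell>\delta\Big).
\]
The part of degree zero in the $\xi_j$ is $-2\lambda\sum_Sc_SW_D(z_S)$. For $|J|\ge2$, the coefficient of $\prod_{j\in J}\tilde\xi_j$ involves $\chi\prod_{j\in J}\one_\eps(z_j)$. For $J=\{j\}$ it involves $\one_\eps(z_j)$ times
\[
\chi-\chi_{z_j}=\sum_Sc_S\,\sigma_{z_{S\cap J}}\,(\sigma_{z_{S\setminus J}}-1).
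\]
None of these coefficients depends on small $\delta$. As $\eps\to0$, the terms with $S\cap J\ne\emptyset$ vanish by Lemma \ref{probes}(ii), and the others converge by Theorem \ref{thm:edge}.
\end{proof}

For example,
\[
\big\langle\cE_\beta^{(1)}(z_1)\,\cE_{-\beta}^{(1)}(z_2)\big\rangle_\C=\frac{1+\cos\beta}{2}\,|z_{12}|^{-4\Delta(\beta)-4/3}.
\]
The existence of this limit was left open in Section 6.2 of the September 2021 version of \cite{CFGK2}. The additional term proportional to $\lambda$ conjectured there does not occur.

\section{The mixed four-point function}\label{sec:mixed}

\begin{corollary}[Simmons--Cardy formula]\label{cor:SC}
With $x$ as in Corollary \ref{cor:GC}, the weight $Z_{\rm twist}:=\hat\alpha_\C(z_3,z_4;z_1,z_2)$ equals
\[
\frac{1}{|z_{34}|^{4/3}|1-x|^{2/3}}\Big[\big|{}_2F_1(-\tfrac23,\tfrac13;\tfrac23;x)\big|^2-\frac{36}{g^6}\,|x|^{2/3}\,\big|{}_2F_1(-\tfrac13,\tfrac23;\tfrac43;x)\big|^2\Big].
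\]
Consequently, with $m_j=K|z_{12}/(z_{1j}z_{2j})|^{2/3}$,
\begin{multline*}
\big\langle\cO_\beta(z_1)\cO_{-\beta}(z_2)\cE(z_3)\cE(z_4)\big\rangle_\C\\
=|z_{12}|^{-4\Delta(\beta)}\Big[\frac{1+\cos\beta}{2|z_{34}|^{4/3}}+\frac{1-\cos\beta}2\,Z_{\rm twist}+\lambda(1-\cos\beta)^2m_3m_4\Big].
\end{multline*}
The structure constants are $C^{\cE}_{\cO_\beta\cO_{-\beta}}=-\sqrt\lambda\,(1-\cos\beta)K$ and $C^{\cE}_{\cE\cE}=6\sqrt{5/\lambda}\;g^{-9/2}$.
\end{corollary}

\begin{proof}
Consider \eqref{incl} with $Y=\{z_1,z_2\}$ and $Z=\{z_3,z_4\}$. The right sides of \eqref{pde} cancel in the alternating sum, so this mass is annihilated by the six-point operator $\cD_2$. In the coordinates $(z_j,v_j)$, the pair $z_j,z_j+v_j$ contributes to $\cD_2$ the term
\[
\frac{\partial_{z_j}}{z_j-z_2}-\frac{v_j\partial_{v_j}}{(z_j-z_2)(z_j+v_j-z_2)} .
\]
Rescale $v_3,v_4$ by a common factor tending to $0$. The convergence in \eqref{split} is locally uniform, so the equation passes to the limit, and $v_j\partial_{v_j}$ becomes $1/3$. By M\"obius covariance $Z_{\rm twist}=|z_{34}|^{-4/3}u(x)$. The limiting equation at $(1,1-x,0,\infty)$ is
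\[
\tfrac32\,\partial_x^2u+\Big(\frac1x-\frac1{1-x}\Big)\partial_xu-\frac{u}{3(1-x)^2}=0,
\]
and $u$ also satisfies the conjugate equation. A basis of solutions is $(1-x)^{-1/3}F_1$ and $(1-x)^{-1/3}x^{1/3}F_2$, where $F_1,F_2$ are the two hypergeometric functions in the statement. Single-valuedness at $0$ gives
\[
u=|1-x|^{-2/3}\big(d_1|F_1|^2+d_2|x|^{2/3}|F_2|^2\big).
\]
Since $\sigma_Y=1-2s(z_1,z_2)$, Lemma \ref{probes} with three probes shows that, as $z_2\to z_1$,
\[
\tfrac12(1-u)\,|z_{34}|^{-4/3}=K|z_{12}|^{2/3}\big(\hat\alpha_\C(z_1,z_3,z_4;\emptyset)+o(1)\big).
\]
Thus $d_1=1$. Also $|u|\le1$, because $|\sigma_Y|=1$. Letting $x\to1$ forces $d_2=-(F_1(1)/F_2(1))^2=-36/g^6$, by Gauss's formula.

The last display now gives $\hat\alpha_\C(z_1,z_3,z_4;\emptyset)=18g^{-6}K^{-1}|z_{13}z_{14}z_{34}|^{-2/3}$. By \eqref{K} and \eqref{split}, $\hat\alpha_\C(z_j;z_1,z_2)=-2m_j$. The remaining statements follow from \eqref{main3}.
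\end{proof}

By the reflection and duplication formulas, these constants are the ones predicted in \cite{CFGK2}.

\section{Conclusions and future work}

Formulas \eqref{main1}--\eqref{main3} determine the correlation functions of all the scalar fields defined in \cite{CFGK2}. We have not constructed the fields of nonzero spin seen in the conformal block expansion of \cite{CFGK1}. Nor do we have explicit formulas in multiply connected domains, although Lemma \ref{probes} holds there. Only the first derivative of $F$ at $t=2/3$ was given a probabilistic meaning. In view of \cite{GC}, it is natural to ask whether $F(\cdot\,;\kappa/4)$ in the plane is the twist correlation of nested CLE$_\kappa$.

\appendix
\section{Proofs}

\begin{proof}[Proof of Lemma \ref{arms}]
Let $\mathfrak b$ be the Brownian loop, $\ell$ its outer boundary, and $I\supset\mathfrak b$ the closed Jordan domain bounded by $\ell$.

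\emph{Topology.} Put $P=\overline{B_{r_1}(z_1)}$ and $Q=\hat\C\setminus B_R(z_1)$. Choose points $p_1,q_1,\dots,p_{\cN_1},q_{\cN_1}$ in cyclic order on $\ell$, with $p_i\in P$ and $q_i\in Q$. For $i\ne l$, it is impossible that $p_i,p_l$ are joined by a path in $I\setminus Q$ and also $q_i,q_l$ by a path in $I\setminus P$. Indeed, the endpoints interlace, so the two paths would have odd intersection number. Closing the first through $P$ and the second through $Q$ adds no intersections. This would give two closed curves on the sphere with odd intersection number.

Suppose $\mathfrak b$ crosses the annulus between $P$ and $Q$ exactly $2m$ times. It then has $m$ excursions from $Q$ that reach $P$, and $m$ excursions from $P$ that reach $Q$. Each $p_i$ lies on one of the former and each $q_i$ on one of the latter. By the previous paragraph, $\cN_1\le m^2$. Moreover, if $\cN_1\ge2$, two excursions of the same kind are disjoint. In that case there are four crossings, two of which avoid the other two.

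If $\cN_j\ge1$, the exterior of $\ell$ contains a path across the $j$th annulus. So there are two crossings of that annulus whose union does not disconnect it.

\emph{Bounded loops.} Restrict to loops in $B_\rho(0)$, with $\rho$ large. Let $M$ count the crossings of the fixed annuli $\{R/2<|w-z_j|<R\}$. It bounds the number of crossings of the annuli $\{r_j<|w-z_j|<R\}$. The mass of $\{M=2m\}$ is $m^{-1}\operatorname{tr}\mathsf K^m$, where $\mathsf K$ is the kernel of one round trip between the two families of circles, killed on leaving $B_\rho(0)$. This kernel has bounded density and total mass at most $1-c/\log\rho$. Hence each moment of $M$ is bounded by a power of $\log\rho$.

Regard a crossing as running from the last visit to one circle to the first visit to the other. Given their endpoints and the rest of the loop, the crossings are independent Brownian excursions in the annuli. Orient each one outward. Between its first visits to radii $2r_j$ and $R/2$, it is an $h$-process whose law is at most $C\log(R/r_j)$ times that of Brownian motion.

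The disconnection exponent of two Brownian paths is $2/3$, and the intersection exponent of two pairs is $35/12$ \cite{LSW1,LSW2}. So for given crossings, the two events above have conditional probability at most $Cr_j^{2/3-\epsilon}$ and $Cr_1^{35/12-\epsilon}$, respectively. Take a union bound over the choice of crossings. This proves both inequalities for loops in $B_\rho(0)$, even with $\cN_1^2$ in place of $\cN_1$, at the cost of a power of $\log\rho$.

\emph{Large loops.} Rescaling the bound just proved, with $k=1$, shows that the relevant loops contained in $B_{2\rho}(0)$ but not in $B_\rho(0)$ have mass $O(\rho^{-1/2})$. Combine the two bounds by H\"older's inequality with exponents $1/(1-\epsilon)$ and $1/\epsilon$, sum over dyadic $\rho$, and rename $\epsilon$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{markov}]
We use the following facts from \cite[Section 4]{Zhan}. Almost every loop has a finite $4/3$-dimensional Minkowski content measure $\mathcal M$, which is locally determined and charges every arc. There are rooted measures $\mu_w$ with $\mu(d\ell)\mathcal M(dw)=\mu_w(d\ell)\,d^2w$. Under $\mu_w$, after a nontrivial stopping time, the loop returns to $w$ as a chordal SLE$_{8/3}$ in the slit domain.

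By scale invariance, almost no loop meets $P$ without meeting its interior. Let $\gamma_w$ be the excursion through $w$. Then
\[
\sum_\gamma F(\gamma,\ell)=\int_{\ell\setminus P}\frac{F(\gamma_w,\ell)}{\mathcal M(\gamma_w)}\,\mathcal M(dw).
\]
Under $\mu_w$, run the loop until it hits $P$. By reversibility of chordal SLE \cite{ZhanR}, we may then run it backward from $w$ until it hits $P$. This reveals $\gamma_w$, and what remains is a chordal SLE$_{8/3}$ in $\hat\C\setminus\gamma_w$. The weight $1/\mathcal M(\gamma_w)$ depends only on $\gamma_w$, so the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{schiffer}]
The Beltrami coefficient of $\psi_\tau$ is linear in $\tau$ on $f(B_{r/2}(z))$, linear in $\bar\tau$ on the mirror image, and zero elsewhere. So $\psi_\tau$ is analytic in $(\tau,\bar\tau)$ \cite{AB}. The derivative $V=\partial_\tau\psi_\tau|_0$ is holomorphic off $f(\overline{B_{r/2}(z)})$ and vanishes at infinity.

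Differentiating $\psi_\tau\circ f=f_\tau\circ\varphi_\tau$ for $r/2<|w-z|<r$ gives
\[
V(f(w))=\partial_\tau f_\tau(w)+\frac{f'(w)}{w-z}.
\]
By Cauchy's formula, $\partial_\tau f_\tau$ is holomorphic in $B_r(z)$. Hence $V$ continues meromorphically with a single simple pole, and $V(w)=f'(z)^2/(w-\zeta)$. The constant term of the displayed identity at $z$ gives $\partial_\tau f_\tau(z)=-\frac32f''(z)$. Differentiating in $\bar\tau$ instead and using reflection gives $\partial_{\bar\tau}f_\tau(w)=\overline{V(\overline{f(w)})}$. This extends to $w=z$ and yields the last formula.
\end{proof}

\begin{proof}[Proof of Lemma \ref{null}]
Let $f$ map $\Omega=\hat\C\setminus\gamma$ onto $\DD$ with $f(z)=0$, and let $x_1,x_2$ be the images of the tips. By Schwarz's lemma, $f(\overline{B_{r/2}(z)})\subset\frac12\overline\DD$. Let $\psi:\DD\to\DD$ be the map induced by $\varphi_\tau$, normalized to fix $0$ and $x_1$.

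\emph{The density.} Let $L$ be the union of $\frac12\overline\DD$ and the radius to the midpoint of the longer arc between $x_1$ and $x_2$. Consider the pairs $(\gamma,\ell)$ for which $f(\ell\setminus\gamma)$ avoids $L$. These loops avoid $\overline{B_{r/2}(z)}$, so $\varphi_\tau$ preserves their mass. By Lemma \ref{markov}, the density exists and equals the probability that the SLE avoids $L$, divided by the probability that the SLE in the deformed domain avoids $\psi(L)$.

If $\Phi:\DD\setminus L\to\DD$ is conformal, the first probability is \cite{LSW3}
\[
\Big|\frac{\Phi'(x_1)\Phi'(x_2)(x_1-x_2)^2}{(\Phi(x_1)-\Phi(x_2))^2}\Big|^{5/8}.
\]
The second is the same expression for $\Phi\circ\psi^{-1}$ at $\psi(x_1),\psi(x_2)$. Therefore
\[
M_\gamma(\tau)=\Big(\frac{\psi'(x_1)\psi'(x_2)(x_1-x_2)^2}{(\psi(x_1)-\psi(x_2))^2}\Big)^{5/8}.
\]

\emph{The bounds.} Schramm's formula \cite{Schr} says that $\EE[\side(\zeta)]=S(\zeta):=\cos\arg\zeta$ in $(\HH,0,\infty)$. Thus $\tilde A_\gamma$ is the cosine of a bounded harmonic function on a disk of radius $r$, and the claim about it follows. Also $\EE_{\varphi_\tau(\gamma)}[\side(z)]=\pm\frac12(\varrho^{1/2}+\varrho^{-1/2})$, where $\varrho=\psi(x_2)/\psi(x_1)$.

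Reflect $\psi$ in the unit circle. Its Beltrami coefficient is $(4\tau/r^2)m+(4\bar\tau/r^2)m^*$, where $|m|,|m^*|\le1$ and the supports lie in $\{|w|\le1/2\}$ and $\{|w|\ge2\}$. Treat $\tau$ and $\bar\tau$ as independent. The solution fixing $0,x_1,\infty$ is holomorphic in both \cite{AB}. By compactness of normalized quasiconformal maps, it is $C^1$-close to the identity near the unit circle when $|\tau|,|\bar\tau|<cr^2$, uniformly in $m$. This proves the claim about $A_\gamma$.

\emph{The identity.} Now let $f:\Omega\to\HH$ send the tips to $0$ and $\infty$, and use the notation of Lemma \ref{schiffer}. Then $A_\gamma(\tau)=\psi_\tau'(0)^{5/8}S(f_\tau(z)-\psi_\tau(0))$ and $\tilde A_\gamma(\eta)=S(f(z+\eta))$. So
\begin{align*}
\partial_\tau A_\gamma(0)&=-\tfrac32f''(z)\,\partial S+f'(z)^2\Big[\frac{(\partial+\bar\partial)S}{\zeta}+\frac{\bar\partial S}{\bar\zeta-\zeta}-\frac{5S}{8\zeta^2}\Big],\\
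\partial_\eta^2\tilde A_\gamma(0)&=f''(z)\,\partial S+f'(z)^2\,\partial^2S .
\end{align*}
The terms with $f''$ cancel in \eqref{nullone}. Write $S=\frac12(\varsigma+\varsigma^{-1})$ with $\varsigma=(\zeta/\bar\zeta)^{1/2}$, and put $T=\zeta\partial$. The remaining terms equal $f'(z)^2\zeta^{-2}$ times
\[
\tfrac32T^2S-\frac{1+\varsigma^2}{2(1-\varsigma^2)}\,TS-\tfrac58S=\big(\tfrac38+\tfrac14-\tfrac58\big)S=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{unique}]
\emph{Finite rank.} By induction on $|\alpha|$, the equations express each derivative $\partial^\alpha U$ through the square-free derivatives $\partial^SU$, $S\subset\{1,\dots,2n\}$. The coefficient of $\partial^SU$ is a homogeneous polynomial of degree $|\alpha|-|S|$ in the $(\zeta_i-\zeta_l)^{-1}$, $i\sim l$. So the vector $(\partial^SU)_S$ solves a closed first-order linear system.

It follows that $U$ is real analytic, and is locally the restriction of a holomorphic solution $\Phi(\zeta_1,\dots,\zeta_{2n})$ to the slice $\zeta_{n+j}=\bar\zeta_j$. Holomorphic solutions form a finite-dimensional space, and they continue along all paths that avoid the coupled diagonals.

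\emph{Behavior at a diagonal.} Let $x=\zeta_i-\zeta_l$ with $i\sim l$, and work near a generic point of $\{x=0\}$. The degree count above shows that $\mathbf V=(x^{|S|}\partial^S\Phi)_S$ satisfies $x\partial_i\mathbf V=\mathsf B\mathbf V$ with $\mathsf B$ holomorphic. Solutions therefore grow at most polynomially. Putting the monodromy in Jordan form, each is a finite sum of terms $x^a(\log x)^m$ times holomorphic functions.

In the coordinates $(x,\zeta_l,\dots)$ we have $x^2\cD_i=x\partial_x(\frac32x\partial_x-\frac12)+x\mathsf L$, where $\mathsf L$ has holomorphic coefficients and differentiates only the other variables. The indicial roots are $0$ and $1/3$. By the Frobenius recursion,
\[
\Phi=\Phi_0+x^{1/3}\Phi_1,
\]
where both summands are solutions, and $\Phi_0,\Phi_1$ are holomorphic and determined by their values on $\{x=0\}$.

\emph{The boundary conditions.} Start from the base point $y_j=\sqrt{-1}\,j$, so that all the $\zeta_i$ lie on the imaginary axis. We claim that $\Phi_0=0$ for each coupled pair of neighbors on this axis. For the pair $y_1,\bar y_1$ in $\HH$, the hypothesis says that $\Phi_0$ vanishes on the real slice of $\{x=0\}$, and so $\Phi_0=0$.

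For $y_j,y_{j+1}$, the diagonals $x=y_j-y_{j+1}=0$ and $x'=\bar y_j-\bar y_{j+1}=0$ are reached together. Their monodromies commute, so by Hartogs' theorem
\[
\Phi=\Phi_{00}+x^{1/3}\Phi_{10}+x'^{1/3}\Phi_{01}+(xx')^{1/3}\Phi_{11}
\]
with holomorphic coefficients. Since $U$ is single-valued, $\Phi_{10}=\Phi_{01}=0$. Since $U\to0$, the function $\Phi_{00}$ vanishes on $\{x=x'=0\}$. Its restriction to $\{x=0\}$ solves an equation of the same form in $x'$, so this restriction vanishes. Hence $\Phi_{00}=0$, proving the claim.

\emph{Conclusion.} For each such pair, $\Phi_1$ is symmetric in $\zeta_i,\zeta_l$. Indeed, exchanging them in $\Phi_1$ produces a solution with the same data on $\{x=0\}$. Therefore
\[
\Psi=\Phi\prod_{i\sim l,\ i<l}(\zeta_i-\zeta_l)^{-1/3}
\]
is invariant under the half-twist of each coupled pair of neighbors. These half-twists generate the braid group $B_{2n}$ if $D=\HH$, and $B_n\times B_n$ if $D=\C$. So $\Psi$ is single-valued. At any generic point of any coupled diagonal this forces $\Phi_0=0$, and so $\Psi$ is holomorphic there. By Hartogs' theorem $\Psi$ is entire. It is homogeneous of negative degree, hence zero.
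\end{proof}

\begin{proof}[Proof of Lemma \ref{coulomb}]
Use $|w-w'|\le(1+|w|)(1+|w'|)$ and $2p+q=E$. At infinity the integrand is then dominated by a product of integrable factors, one for each mobile particle. They are $(1+|w|)^{-4\re t}$ in $\C$, $(1+|w|)^{-6\re t}$ in $\HH$, and $(1+|u|)^{-2\re t}$ on $\R$. The singularities at unit charges are integrable.

Applying \eqref{fp} in several variables requires mixed derivatives of order at most one in each variable. These are continuous, because each factor $|w-w'|^{4t}$ is $C^2$ and involves only two variables. This proves continuity and holomorphy. Homogeneity follows by scaling.

(i) For $\Phi=\prod_{m<l}(\zeta_m-\zeta_l)^{te_me_l/2}$ and a particle $i$ of charge $1$, direct differentiation gives
\[
\Big[\frac1t\partial_i^2+\sum_{m\ne i}\Big(\frac{\partial_m}{\zeta_m-\zeta_i}-\frac{h(e_m)}{(\zeta_m-\zeta_i)^2}\Big)\Big]\Phi=0,\qquad h(e)=\frac t4e^2+\frac{t-1}2e .
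\]
Here $h(1)=h$ and $h(-2)=1$. The integrand $e^{tH}$ is such a product times its conjugate counterpart in the plane. In the half-plane it is one such product over all particles and images, up to a locally constant phase. Hence, away from collisions,
\[
\cD_i^te^{tH}=-\sum_m\partial_m\Big(\frac{e^{tH}}{\zeta_m-\zeta_i}\Big),
\]
where $m$ runs over the mobile particles and, in $\HH$, their images. No boundary terms arise from $\R$ or from collisions between mobile particles, since $e^{tH}$ is $C^1$ and vanishes there.

To handle a collision of a mobile particle $w$ with a fixed point $y$, multiply the integrand by smooth radial cutoffs at $|w-y|\asymp\epsilon$. The error terms are those in which a derivative falls on a cutoff. Each of them contains $m\le2$ factors of the form $(w-y)^{-1}$ or its conjugate, all of the same kind. These multiply radial weights $O(|w-y|^{-2\re t})$ and a function that is $C^m$ in the variables concerned, and at least one variable is confined to $|w-y|\asymp\epsilon$. Integrating over the angles gains one factor $|w-y|$ for each singular factor, by Taylor's formula. So the error is $O(\epsilon^{2-2\re t})$, and $\cD_i^tF=0$ in distributions.

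(ii) For $\phi\in C_c^1$ we have the exact identity
\[
\int\frac{\phi(w)\,d^2w}{|w-z|^{2t}|w-z-v|^{2t}}=\mathsf a(t)\,|v|^{2-4t}\phi(z)+\int_\C\frac{\phi(w)-\phi(z)}{|w-z|^{2t}|w-z-v|^{2t}}\,d^2w .
\]
By scaling, the last functional differs from \eqref{fp} by $O(|v|^{3-4\re t}\|\phi\|_{C^1})$. Use this identity for each mobile particle near $z$, and recall the prefactor $|v|^t$. The term with no point mass is $|v|^t(F(2z,\by)+O(|v|^{1/4}))$. Terms with two or more point masses vanish, because of the repulsion between mobile particles.

There are $p$ equal terms with one point mass. In them the other particles feel an extra factor $|w-z|^{4t}$, so no subtraction occurs at $z$. Their weight becomes $|w-z|^{2t}/|w-z-v|^{2t}$, which is $1+O(|v|)$ in $L^1$ near $z$ and in $C^1$ away from $z$. The three particles at $z$ have total charge zero, so all their other interactions cancel up to a factor $1+O(|v|)$. These terms give $|v|^{2-3t}(F(\by)+O(|v|))$.

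(iii) Let $d=2\im z$. After division by $F(z)$, the self-interaction of $z$ becomes $(\mathsf b/\mathsf b_0)\,d^{2t-1}$. We have $|w-\bar w|\le2|w-\bar z|$ for $w\in\HH$, so the remaining integrand is uniformly integrable in the variables $w$. Hence the term with $q=0$ tends to zero.

If $q\ge1$, let $u_1$ be the boundary particle closest to $\re z$; this choice yields a factor $q$. The measure $\mathsf b_0^{-1}d^{2t-1}|u_1-z|^{-2t}du_1$ has total mass one and bounded variation, and it concentrates at $\re z$. For the other boundary particles, $|u-u_1|\le2|u-z|$. So the rest of the integrand is uniformly integrable, and we may pass to the limit. The particles $z,\bar z,u_1$ have total charge zero and decouple, leaving $F(\by)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{probes}]
\emph{One-point estimates.} Consider a chordal SLE$_{8/3}$ in a simply connected domain $\Omega\supset B_r(z)$. Let $\theta$ be the argument of $z$ after mapping to $(\HH,0,\infty)$, and put $\mathcal G=\operatorname{crad}_\Omega(z)^{-2/3}\sin^2\theta$. We claim that there are $c_1,c_2,\omega>0$ such that, for $\eps\ll r$,
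\begin{equation}\label{onept}
\EE[X]=\mathcal G+O\big(r^{-2/3}(\eps/r)^\omega\big),\qquad \eps^{-2/3}\,\EE[\side(z)\one_\eps(z)]=O\big(r^{-2/3}(\eps/r)^\omega\big),
\end{equation}
where $X$ is a probe of size $\eps$ of either type. By Koebe's distortion theorem it suffices to work in a standard domain.

In $\DD$, the curve meets $B_\eps(0)$ with probability $c\,\eps^{2/3}\sin^2\theta\,(1+O(\eps^\omega))$, uniformly in $\theta$ \cite{LR}. In $\HH$, by \cite{BV}, it separates points $z,z'$ with arguments $\theta,\theta'$ with probability
\[
\sin^2\frac{\theta-\theta'}2+\frac12\sin\theta\sin\theta'\;\varsigma\,{}_2F_1(1,\tfrac43;\tfrac53;1-\varsigma),\qquad \varsigma=\frac{|z-z'|^2}{|z-\bar z'|^2}.
\]
As $\varsigma\to0$, we have $\varsigma\,{}_2F_1=c'\varsigma^{1/3}+O(\varsigma)$ with $c'>0$. These two facts give the first estimate.

For the second, let $k_\eps(\theta)=\EE[\side(0)\one_\eps(0)]/\sin^2\theta$ in $\DD$. It is $O(\eps^{2/3})$, and it is odd under $\theta\mapsto\pi-\theta$. Run the curve until the conformal radius at $0$ is $e^{-T}=\sqrt\eps$, and weight by the martingale $e^{2T/3}\sin^2\theta_T$. The Markov property, the distortion theorem and the hitting estimate give
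\[
k_\eps(\theta)=\eps^{1/3}\,\EE^*_\theta\big[k_{\sqrt\eps}(\theta_T)\big]+O(\eps^{2/3+\omega})
\]
for some $\omega>0$. Under the weighted law, $\theta_T$ converges exponentially fast in total variation, uniformly in $\theta$, to the symmetric density proportional to $\sin^3$ \cite{LWs,LR}. This proves \eqref{onept}, after decreasing $\omega$.

\emph{Changing one probe.} Suppose $\eps_1$ is the smallest size. Let $X_1'$ be any probe at $z_1$ with size in $[\eps_1,2\eps_1]$. The function
\[
G=\one_{\ell\subset D}\,(\sigma_Y-\one_{k=1})\prod_{j\ge2}X_j
\]
is remote from $z_1$ and is $O(\prod_{j\ge2}\eps_j^{-2/3})$. It vanishes unless the loop meets every $\overline{B_{\eps_j}(z_j)}$, $j\ge2$. Apply \eqref{local} to $X=X_1-X_1'$, with $P=\overline{B_r(z_1)}$ and $r=\eps_1^{1/2}$. By \eqref{onept} and Lemma \ref{arms},
\[
|\mu(GX)|\le C\prod_{j\ge2}\eps_j^{-\epsilon}\,\Big(r^{-\epsilon}(\eps_1/r)^\omega+\eps_1^{-2/3}r^{35/12-\epsilon}\Big)\le C\eps_1^{\omega'}
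\]
for some $\omega'>0$, provided that $\epsilon$ is small.

\emph{Convergence.} Start from any probes of sizes at most $\eps$. Repeatedly double the smallest size, capping it at $\eps$, until all sizes equal $\eps$. Then change the types and directions at will. The errors form $k$ geometric series, with sum $O(\eps^{\omega'})$. So the quantities in (i) form a Cauchy family with the stated rate.

For (ii), suppose the factor $\sigma(z_1)=o\,\side(z_1)$ is present. Absorb $o$ and the other signs into $G$, which remains remote. Then repeat the estimate with $X=\side(z_1)X_1$, using the second part of \eqref{onept}.
\end{proof}

\end{document}
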